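# The current of the exclusion process in Sinai's random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the exclusion process on $\mathbb Z$ whose particles are Sinai walks in one common static environment. For every macroscopic initial profile, we prove that the current and the configuration at time $t$ have a scaling limit on the spatial scale $(\log t)^2$. The limit is a deterministic functional of the Brownian potential, and its density takes only the values $0$ and $1$. We construct it as the unique solution of a threshold evolution in logarithmic time and give a product formula for it. At constant initial density, the current and the displacement of a tagged particle, divided by $(\log t)^2$, converge to non-Gaussian laws that are universal up to scale.

## 1. Introduction

This paper concerns the current of an interacting particle system in a static random environment. Each particle attempts the jumps of a random walk in random environment (RWRE) on $\mathbb Z$. All particles see the same environment, and jumps to occupied sites are suppressed.

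For independent particles with positive speed, Peterson and Seppäläinen [19] showed that the leading fluctuations of the current come from the environment and converge to a Brownian motion. Their question was how disorder changes the universal laws for currents in one dimension. Their analysis uses the independence of the particles and the central limit theorem for one walk. We treat a case where neither is available: the particles exclude each other, and the environment is Sinai's recurrent one.

We obtain the full scaling limit. On $n$ sites the potential has size $\sqrt n$, and the natural times are $e^{\Gamma\sqrt n}$ with $\Gamma>0$. At such a time the particles fill the valleys of the potential up to locally constant levels, like lakes. A particle at the surface of a lake can climb a height $\Gamma\sqrt n$, and a hole can descend by the same amount. Thus the particles can move together through slopes twice as high as a single walker can cross. As $\Gamma$ grows, lakes drain into one another. The resulting evolution is nonlinear and depends on its history, but it is determined by the initial profile and the limiting potential.

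The proof has three ingredients. The first is a moving particle inequality with the exact exponential constant, which shows that every transition with a barrier below $\Gamma\sqrt n$ does take place. The second is a comparison with reversible processes, which shows that nothing else does. The third is a uniqueness theorem for the macroscopic evolution. Tilting the potential orders the solutions, so all but countably many tilts give uniqueness, and the Cameron–Martin theorem transfers this to zero tilt.

### Literature

The $(\log t)^2$ limit theorem for one walker is due to Sinai [23], and Kesten [10] computed the limit law. The evolution of its valleys in logarithmic time is the subject of the renormalization in [15]. Independent transient walks in a common environment are studied in [19] and [6].

For exclusion, Chayes and Liggett [3] showed that the stationary flux vanishes when the local drift takes both signs. Schmid [22] and Lacoin and Yang [13] bounded the mixing time in transient environments; the latter paper explicitly leaves the recurrent case aside. Hydrodynamics for zero-range particles in a weakened, locally averaged Sinai-type environment is treated in [14].

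In physics, the observation that a half-filled slope conducts at the square root of the one-particle rate goes back to [21, 24]; see also [12]. For the recurrent case, logarithmically slow transport and coarsening were predicted by Juhász, Santen and Iglói [8, 9] and tested numerically in [7]. To our knowledge, no proof of the order $(\log t)^2$ for exclusion, and no description of the limit, has been published.

Some of our tools have familiar origins. The entropy argument is that of [5]. Moving particle inequalities for bounded disorder appear in [4, 20]. Lemma 3.4 below is a version of the bound on the flow through a trap in [13]. The product formula is in the spirit of Moreau's sweeping process [18] and of monotone approximation schemes [2]. Absorbing an exceptional parameter value into the disorder recalls [1].

### Organization of the paper

Section 2 defines the model and the limit and states the results. Section 3 reviews the couplings and reversible measures that we use, and derives the microscopic estimates. Section 4 studies the macroscopic evolution. Section 5 proves the theorems. The Appendix proves the moving particle inequality.

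## 2. Description of the model and main results

An environment is a sequence $\omega=(\omega_x)_{x\in\mathbb Z}$ with law $P$. Given $\omega$, the process $\eta_t\in\{0,1\}^{\mathbb Z}$ evolves as follows. A particle at $x$ jumps to $x+1$ at rate $\omega_x$ and to $x-1$ at rate $1-\omega_x$, provided the target site is empty. We write $\mathbb P$ for the joint law of the environment and the process.

**Assumption 1.** The $\omega_x$ are i.i.d. with values in $[\kappa,1-\kappa]$, for some $\kappa>0$.

**Assumption 2.** With $\rho_x=(1-\omega_x)/\omega_x$, we have $E_P\log\rho_0=0$ and $\sigma^2:=E_P(\log\rho_0)^2>0$.

Define the potential by $V(0)=0$ and
$$V(x+1)-V(x)=\log\frac{1-\omega_{x+1}}{\omega_x}.$$
It differs by a bounded amount from the partial sums of $\log\rho_x$. Hence $W_n(x)=n^{-1/2}V(nx)$ converges in distribution to $W=\sigma B$, where $B$ is a two-sided standard Brownian motion. Functions on $\mathbb Z$ are always interpolated linearly.

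Let $J_t(x)$ be the net number of jumps from $x$ to $x+1$ up to time $t$. The height function $H_t$ is defined by
$$H_0(0)=0,\qquad H_t(x-1)-H_t(x)=\eta_t(x),\qquad H_t(x)=H_0(x)+J_t(x).$$
Put $h^n_t(x)=n^{-1}H_t(nx)$. A *profile* is a nonincreasing $1$-Lipschitz function $h$ on an interval, and its *density* is $-h'$.

**Assumption 3.** The initial configuration may depend on $n$ and on $\omega$. There is a deterministic profile $g$ such that $h^n_0\to g$ locally uniformly, in probability.

We now define the limit. Let $W$ be any continuous function on a closed interval $I$, and let $\gamma>0$. For distinct $x,y\in I$, write $x\to y$ if the following hold.

- **(P1)** $W(y)<W(x)$.
- **(P2)** $W(y)-\gamma<W(z)<W(x)+\gamma$ for all $z$ between $x$ and $y$.
- **(P3)** $W(z')-W(z)<2\gamma$ whenever $z$ comes before $z'$ on the way from $x$ to $y$.

A point is *occupied* for a profile $h$ if it belongs to the support of $-h'$. It is *vacant* if it belongs to the support of $1+h'$. Both sets are closed, and they cover $I$. A pair $(x,y)$ is *unstable* if $x$ is occupied, $y$ is vacant and $x\to y$. We call $h$

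- a *$\gamma$-ceiling* if it has no unstable pair with $x<y$;
- a *$\gamma$-floor* if it has no unstable pair with $x>y$;
- *$\gamma$-stable* if it is both.

When $I$ is compact, there is a least $\gamma$-ceiling $C_\gamma h$ above $h$ and a greatest $\gamma$-floor $F_\gamma h$ below $h$ (Lemma 4.1).

Let $D\subset(0,\infty)$ be nonempty, countable and closed under multiplication by positive rationals. On a compact interval, a *solution* started from $g$ is a family of profiles $(h_\gamma)_{\gamma\in D\cup\{0\}}$ with $h_0=g$ and the following properties.

- **(S1)** For $\gamma\in D$, the profile $h_\gamma$ is $\gamma$-stable.
- **(S2)** If $\gamma<\gamma_1$ belong to $D\cup\{0\}$ and $\gamma_2>\gamma_1$, then $F_{\gamma_2}h_\gamma\le h_{\gamma_1}\le C_{\gamma_2}h_\gamma$.

Condition (S1) says that all available moves have been made. Condition (S2) says that no more mass has moved than stability requires. Finally, for $\Gamma>0$ and $k\in\mathbb N$, put $\gamma_i=i\Gamma/k$ and
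$$\Pi_k=C_{\gamma_k}F_{\gamma_k}\cdots C_{\gamma_2}F_{\gamma_2}\,C_{\gamma_1}F_{\gamma_1}\,g .\tag{2.1}$$

**Theorem 2.1.** *Let $W=\sigma B$, let $g$ be a profile on $\mathbb R$, and let $\Gamma>0$.*

*(a) On $[-M,M]$, $M\in\mathbb N$, the products $\Pi_k$ converge uniformly to a profile $S^M_\Gamma g$, almost surely. For each $D$ as above, $(S^M_\gamma g)_{\gamma\in D}$ is almost surely the unique solution started from $g$.*

*(b) Almost surely, $S^M_\Gamma g$ converges locally uniformly, as $M\to\infty$, to a $\Gamma$-stable profile $S_\Gamma g$ on $\mathbb R$.*

*(c) Almost surely, there are levels $\mu_i$ and a locally finite family of disjoint open intervals $K_i$, each a component of $\{|W-\mu_i|<\Gamma\}$, with the following property. The density of $S_\Gamma g$ equals $\mathbf 1\{W<\mu_i\}$ a.e. on $K_i$, and is identically $0$ or identically $1$ on each interval between the $K_i$.*

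The intervals $K_i$ are the lakes of the Introduction. The main result identifies $S_\Gamma g$ as the limit of the particle system.

**Theorem 2.2.** *Let Assumptions 1–3 hold. For $j=1,\dots,m$, let $T_n^j$ be times with $n^{-1/2}\log T^j_n\to\Gamma_j\in(0,\infty)$. Then, under $\mathbb P$,*
$$\big(W_n,\ h^n_{T^1_n},\dots,h^n_{T^m_n}\big)\ \Longrightarrow\ \big(W,\ S_{\Gamma_1}g,\dots,S_{\Gamma_m}g\big)$$
*for locally uniform convergence. Jointly with this, the occupation fields $x\mapsto\eta_{T^j_n}(\lceil nx\rceil)$ converge in $L^1_{\rm loc}$ to the densities of the $S_{\Gamma_j}g$.*

The randomness of the jumps is absent from the limit. In particular, two independent copies of the process in the same environment agree at all but $o(n)$ of the sites in $[-n,n]$. This is the many-particle form of Sinai's localization.

We record two special cases. Let $\mathcal J_\alpha$ denote $S_1g(0)$ when $W=B$ and $g(x)=-\alpha x$.

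**Corollary 2.3.** *Let Assumptions 1 and 2 hold, and suppose that $H_0(x)/x\to-\alpha$ in probability as $|x|\to\infty$, where $0<\alpha<1$. Let $X_t$ be the position of the particle that starts first to the right of the origin. Then*
$$\frac{\sigma^2J_t(0)}{(\log t)^2}\Longrightarrow\mathcal J_\alpha,\qquad \frac{\sigma^2X_t}{(\log t)^2}\Longrightarrow\frac{\mathcal J_\alpha}{\alpha}.$$
*The law of $\mathcal J_\alpha$ is symmetric. There are constants $0<c<C$ such that $e^{-Cr}\le\mathbb P(\mathcal J_\alpha>r)\le e^{-cr}$ for all large $r$.*

**Corollary 2.4.** *For the step profile $g(x)=\max(-x,0)$, the limit $S_\Gamma g$ is the least $\Gamma$-ceiling on $\mathbb R$ above $g$.*

**Remark 2.5.** The proofs of the two theorems use only uniform ellipticity and the convergence of $W_n$. They therefore cover bond disorder, and also environments with a bias of order $n^{-1/2}$, for which $W$ is a Brownian motion with drift. We do not compute the law of $\mathcal J_\alpha$ in closed form. Nor do we identify the smaller fluctuations around the quenched mean, which form the second level of the picture in [19].

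## 3. Review of couplings and reversible measures

It is convenient to allow general rates. Across the bond $x$, which joins the sites $x$ and $x+1$, particles jump right at rate $p_x$ and left at rate $q_x$, where $p_x,q_x\in[\kappa,1]$. The potential satisfies $V(x+1)-V(x)=\log(q_x/p_x)$, so its increments are bounded by $K:=\log(1/\kappa)$. Our model is the case $p_x=\omega_x$, $q_x=1-\omega_{x+1}$. In this section the rates and the initial configuration are fixed, $\mathbf P$ refers to the jumps, and $C$ depends only on $\kappa$.

The *closed process* on $[a,b]$ uses only the bonds $a<x<b$. It has $N=b-a$ sites, and its heights at $a$ and $b$ are constant.

We drive all processes by the same Poisson clocks, a right clock and a left clock for each bond [16]. This coupling preserves the order of height functions. Indeed, suppose that $H\le H'$ and $H(x)=H'(x)$. If $H$ can increase at $x$, then so can $H'$, and if $H'$ can decrease at $x$, then so can $H$. The same reasoning gives the local version:

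**(M)** If $H\le H'$ on $[a,b]$ at time $0$, and at the points $a$ and $b$ up to time $T$, then $H\le H'$ on $[a,b]$ up to time $T$.

Order is also preserved if some left jumps of $H'$ are suppressed. Adding an integer to a height function does not change its dynamics.

The closed process with a given number of particles is reversible for
$$\pi(\eta)\propto\exp\Big(-\sum_xV(x)\eta(x)\Big).$$
Its Dirichlet form satisfies
$$\mathcal E(f)\ \ge\ \kappa\sum_{\{\xi,\xi'\}}\max\{\pi(\xi),\pi(\xi')\}\,\big(f(\xi)-f(\xi')\big)^2,\tag{3.1}$$
where the sum is over pairs of configurations that differ by one jump. Let $\eta^{xy}$ be $\eta$ with the values at $x$ and $y$ exchanged. The next lemma is proved in the Appendix.

**Lemma 3.1.** *Let $x\ne y$ be sites of a closed process on $N$ sites, and let $G\ge0$. Suppose that (P1)–(P3) hold with $V$ in place of $W$, with $G$ in place of $\gamma$, and with weak inequalities. Then for every $f$,*
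$$\sum_{\eta:\ \eta(x)=1,\ \eta(y)=0}\pi(\eta)\big(f(\eta^{xy})-f(\eta)\big)^2\le CN^6e^{G}\,\mathcal E(f).$$

**Lemma 3.2.** *For every initial configuration and every $T>0$, there is a deterministic $t\in[T/2,T]$ such that, for all $x,y,G$ as in Lemma 3.1,*
$$\mathbf P\big(\eta_t(x)=1,\ \eta_t(y)=0\big)\le 2e^{V(y)-V(x)}+CN^8e^G/T .$$

*Proof.* Let $f_t$ be the density of $\eta_t$ with respect to $\pi$. The relative entropy is at most $\log(1/\min\pi)\le CN^2$, and it decreases at rate at least $4\mathcal E(\sqrt{f_t})$ [11, Appendix 1]. So $\mathcal E(\sqrt{f_t})\le CN^2/T$ for some $t\in[T/2,T]$. Now multiply the inequality
$$f_t(\eta)\le2f_t(\eta^{xy})+2\big(\sqrt{f_t(\eta)}-\sqrt{f_t(\eta^{xy})}\big)^2$$
by $\pi(\eta)$, and sum over $\eta$ with $\eta(x)=1$ and $\eta(y)=0$. For these $\eta$ we have $\pi(\eta)=e^{V(y)-V(x)}\pi(\eta^{xy})$, which bounds the first sum. Lemma 3.1 bounds the second. ∎

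For a real function $\mu$ on the sites, let $\nu_\mu$ be the product measure with
$$\nu_\mu\big(\eta(x)=1\big)=\big(1+e^{V(x)-\mu(x)}\big)^{-1}.$$
Call the bond $x$ *falling* if $\mu(x)>\mu(x+1)$.

**Lemma 3.3.** *Consider a closed process on $N$ sites. Suppose that $\nu_\mu(\eta(x)=1,\eta(x+1)=0)\le\varepsilon$ for every falling bond $x$. There is a stationary closed process $\zeta$ with marginal $\nu_\mu$, driven by the same clocks, with the following property. For any choice of the additive constant in its height function $H^\zeta$, the probability that $H_0\le H_0^\zeta$ but $H_t\not\le H^\zeta_t$ for some $t\le T$ is at most $NT\varepsilon$.*

*Proof.* Suppress all jumps of $\zeta$ across falling bonds. On every other bond, keep the right rate, and thin the left rate to $q_xe^{\mu(x)-\mu(x+1)}\le q_x$. Then $\nu_\mu$ satisfies detailed balance, and we start $\zeta$ from it.

The order can break only if the right clock of a falling bond $x$ rings while $\zeta(x)=1$ and $\zeta(x+1)=0$. By stationarity, the expected number of such rings up to time $T$ is at most $NT\varepsilon$. ∎

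**Lemma 3.4.** *Let $a<b$. Consider the process on $\mathbb Z$, or a closed process whose sites include $a-1,\dots,b+1$. If $V(b)>V(a)$, then with probability at least $1-2Te^{-|V(b)-V(a)|/2}$,*
$$J_t(x)\le|x-a|+|x-b|+1\qquad\text{for all $x$ and all } t\le T .$$
*If $V(b)<V(a)$, the same bound holds for $-J_t(x)$.*

*Proof.* Let $\zeta$ be full to the left of $a$ and empty to the right of $b$. On the sites $a,\dots,b$, let it be the stationary closed process with law $\nu_\mu$, where $\mu\equiv(V(a)+V(b))/2$. Normalize it by $H^\zeta(b)=H_0(a-1)$. Then $H_0\le H_0^\zeta$.

The only suppressed right jumps are across the bonds $a-1$ and $b$. They require $\zeta(a)=0$ and $\zeta(b)=1$, respectively, and each of these events has probability at most $e^{-(V(b)-V(a))/2}$. As in Lemma 3.3, the order therefore persists up to time $T$ with the stated probability. It remains to note that
$$H^\zeta_t(x)\le H_0(a-1)+(b-x)^+\le H_0(x)+(x-a+1)^++(b-x)^+ .$$
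The second claim follows by reflection. ∎

## 4. The macroscopic evolution

In this section $W$ is deterministic and continuous. The interval $I$ is compact, except in Lemma 4.5. The reflection $W(x)\mapsto W(-x)$, $h(x)\mapsto-h(-x)$ exchanges ceilings and floors, so each statement about ceilings has a counterpart for floors.

We call $W$ *rough* if the set of points where it has a finite approximate derivative is Lebesgue null. A rough function cannot agree with a monotone function on a set of positive measure. In particular, its level sets are null, and it is monotone on no interval. Roughness is preserved by adding a linear function.

Brownian motion is almost surely rough. To see this, fix $x$, and consider the fraction of $y\in[x,x+s]$ with $|B(y)-B(x)|\le s^{3/4}$. Its expectation tends to $0$ as $s\downarrow0$, whereas a finite approximate derivative at $x$ would make it tend to $1$. Now apply Fubini's theorem.

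The following criterion is immediate from the definition:

**(L)** Suppose that $W(y)<W(x)$. Suppose also that some function $m$, nonincreasing on the way from $x$ to $y$, takes values in $[W(y),W(x)]$ and satisfies $|W-m|<\gamma$. Then $x\to y$.

**Lemma 4.1.** *The set of pairs $(W,h)$ such that $h$ is a $\gamma$-ceiling for $W$ is closed under uniform convergence. The minimum of two $\gamma$-ceilings is a $\gamma$-ceiling. Consequently $C_\gamma h$ exists. It is nondecreasing in $h$ and in $\gamma$, commutes with the addition of constants, and is Borel in $(W,h)$.*

*Proof.* The relation $x\to y$ is open in $(W,x,y)$. If $h_k\to h$, then any neighborhood of an occupied point of $h$ contains an occupied point of $h_k$ for large $k$, and the same holds for vacant points. This proves closedness.

Next we claim that
$$x\to y\ \text{ and }\ x<z<y\quad\Longrightarrow\quad x\to z\ \text{ or }\ z\to y .\tag{4.1}$$
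If $x\to z$ fails, then $W(z)\ge W(x)$ or $\min_{[x,z]}W\le W(z)-\gamma$. If $z\to y$ fails, then $W(z)\le W(y)$ or $\max_{[z,y]}W\ge W(z)+\gamma$. Each of the four combinations contradicts one of (P1)–(P3) for $(x,y)$. This proves (4.1).

Let $h^1$ and $h^2$ be ceilings, and suppose that $h=\min(h^1,h^2)$ has an unstable pair $x<y$. By openness, we may assume that $x$ and $y$ are interior points where all three functions are differentiable, with $h'(x)<0$ and $h'(y)>-1$. Say $h(x)=h^1(x)$. Then $x$ is occupied for $h^1$. So $y$ is not vacant for $h^1$, which forces $h(y)=h^2(y)<h^1(y)$. Hence $y$ is vacant for $h^2$.

Since $h^1-h^2$ is larger at $y$ than at $x$, there is $z\in(x,y)$ with $(h^1)'(z)>(h^2)'(z)$. This point is vacant for $h^1$ and occupied for $h^2$. By (4.1), one of $h^1,h^2$ has an unstable pair, a contradiction.

The constant $\max h$ is a ceiling above $h$. The infimum of all ceilings above $h$ is a uniform limit of finite minima, and so is a ceiling. Closedness makes $C_\gamma h(x)$ lower semicontinuous in $(W,h)$. The other assertions follow from the definition. ∎

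**Lemma 4.2.** *If $W$ is rough, then $C_\gamma g\to g$ and $F_\gamma g\to g$ uniformly as $\gamma\downarrow0$.*

*Proof.* Suppose that $a<b$ and $W(b)-W(a)\ge2\gamma$, and put $\mu=(W(a)+W(b))/2$. Let $\psi$ be the profile with $\psi(b)=g(a)$ whose density is $1$ to the left of $a$, is $\mathbf 1\{W<\mu\}$ on $[a,b]$, and is $0$ to the right of $b$.

Take an occupied $x$ and a vacant $y>x$. If both lie in $[a,b]$, then (P1) fails. If exactly one does, then (P2) fails at $a$ or at $b$. If neither does, then (P3) fails. Thus $\psi$ is a ceiling. Since $\psi\ge g$,
$$C_\gamma g(x)\le\psi(x)\le g(x)+|x-a|+|x-b| .$$
Cover $I$ by finitely many short intervals. As $W$ is monotone on none of them, each contains such a pair $(a,b)$ once $\gamma$ is small. ∎

Write $W_\theta(x)=W(x)-\theta x$. For $\theta>0$, this tilt favors motion to the right.

**Lemma 4.3.** *Let $\theta>0$.*

*(a) A $\gamma$-ceiling for $W$ is a $\gamma$-ceiling for $W_{-\theta}$. A $\gamma$-floor for $W$ is a $\gamma$-floor for $W_\theta$.*

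*(b) For each $\gamma_*>0$ there is $\delta>0$ such that the following holds for all $\gamma\ge\gamma_*$. Every $\gamma$-ceiling for $W_\theta$ is a $(\gamma+\delta)$-ceiling for $W$, and every $\gamma$-floor for $W_{-\theta}$ is a $(\gamma+\delta)$-floor for $W$.*

*Proof.* For $x<y$, each of (P1)–(P3) is an upper bound on increments $W(z')-W(z)$ with $z\le z'$. Passing from $W$ to $W_\theta$ lowers such an increment by $\theta(z'-z)$. This gives (a).

By uniform continuity, an increment of $W_\theta$ of size at least $\gamma_*$ has $z'-z\ge\ell$, for some $\ell>0$. The corresponding increment of $W$ is then larger by at least $\theta\ell$. So (b) holds with $\delta=\theta\ell$. ∎

Fix $g$ and $\Gamma$. Let $\underline S(\theta)$ and $\overline S(\theta)$ be the pointwise lower and upper limits, as $k\to\infty$, of the products (2.1) formed with the potential $W_\theta$.

**Proposition 4.4.** *Let $W$ be rough and let $\Gamma\in D$. Every solution $(h_\gamma)$ for $W$ started from $g$ satisfies*
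$$\overline S(-\theta)\le h_\Gamma\le\underline S(\theta)\qquad\text{for all }\theta>0 .$$

*Proof.* Fix $\varepsilon>0$. By Lemma 4.2, choose $\gamma_*<\Gamma/2$ so that $C_{2\gamma_*}g$ and $F_{2\gamma_*}g$ are within $\varepsilon$ of $g$ for each of the potentials $W$, $W_\theta$ and $W_{-\theta}$. Take $\delta$ from Lemma 4.3(b). Let $k$ be so large that $\Gamma/k<\min(\delta,\gamma_*)$, and choose $j$ with $\gamma_*\le\gamma_j<2\gamma_*$.

Let $C_i$ and $F_i$ be the operators at threshold $\gamma_i$ for one of the two tilted potentials. Put $\phi_0=g$ and $\phi_i=C_iF_i\phi_{i-1}$. A ceiling or floor at threshold $2\gamma_*$ is also one at every smaller threshold. So $\phi_0,\dots,\phi_j$ stay between the corresponding $F_{2\gamma_*}g$ and $C_{2\gamma_*}g$. Also, $h_{\gamma_j}$ is within $\varepsilon$ of $g$ by (S2). Hence $|h_{\gamma_j}-\phi_j|\le2\varepsilon$.

*Upper bound.* Use $W_\theta$, and suppose that $h_{\gamma_i}\le\phi_i+2\varepsilon$ for some $i\ge j$. By Lemma 4.3(b), $\phi_i$ is a $(\gamma_i+\delta)$-ceiling for $W$. So (S2) gives $h_{\gamma_{i+1}}\le\phi_i+2\varepsilon$. By (S1) and Lemma 4.3(a), $h_{\gamma_{i+1}}$ is a $\gamma_{i+1}$-floor for $W_\theta$. Therefore
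$$h_{\gamma_{i+1}}\le F_{i+1}\phi_i+2\varepsilon\le\phi_{i+1}+2\varepsilon .$$

*Lower bound.* Use $W_{-\theta}$, and suppose that $h_{\gamma_i}\ge\phi_i-2\varepsilon$. The profile $F_{i+1}\phi_i$ lies below $\phi_i$ and is a $(\gamma_{i+1}+\delta)$-floor for $W$. So (S2) gives $h_{\gamma_{i+1}}\ge F_{i+1}\phi_i-2\varepsilon$. Since $h_{\gamma_{i+1}}$ is a $\gamma_{i+1}$-ceiling for $W_{-\theta}$,
$$h_{\gamma_{i+1}}\ge C_{i+1}F_{i+1}\phi_i-2\varepsilon=\phi_{i+1}-2\varepsilon .$$

By induction, both bounds hold at $\gamma_k=\Gamma$. Let $k\to\infty$ and then $\varepsilon\to0$. ∎

**Lemma 4.5.** *Let $W$ be rough on $\mathbb R$. Every $\Gamma$-stable profile on $\mathbb R$ has the form described in Theorem 2.1(c).*

*Proof.* Let $Z$ be the set of points that are both occupied and vacant. For $x\in Z$, let $K(x)$ be the component of $\{|W-W(x)|<\Gamma\}$ that contains $x$.

Take $y\in K(x)$ and apply (L) with $m\equiv W(x)$. If $W(y)<W(x)$, then $x\to y$, so $y$ is not vacant. If $W(y)>W(x)$, then $y\to x$, so $y$ is not occupied. Hence the density is $\mathbf 1\{W<W(x)\}$ a.e. on $K(x)$.

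Suppose that $x,x'\in Z$, that $W(x)>W(x')$, and that $K(x)$ meets $K(x')$. These intervals then share a point $z$ between $x$ and $x'$. Let $m$ equal $W(x)$ before $z$ and $W(x')$ after $z$. Then (L) gives $x\to x'$, which is impossible. So the intervals $K(x)$ are equal or disjoint.

On each bounded $K(x)$, the oscillation of $W$ is at least $\Gamma$. The family is therefore locally finite. Finally, an interval that avoids $Z$ is connected, so it is entirely occupied or entirely vacant. ∎

## 5. Convergence of the current

We first work on $I=[-M,M]$, with $M\in\mathbb N$. Fix a rough $W$, a profile $g$, and a deterministic sequence of rates and initial configurations such that $W_n\to W$ and $h^n_0\to g$ uniformly on $I$. Until further notice, $h^n_t$ is the rescaled closed process on $[-Mn,Mn]$. Such a sequence exists for every $W$ and $g$: approximate $W$ by $\sqrt n$-Lipschitz functions to obtain the potentials.

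**Proposition 5.1.** *Suppose that $n^{-1/2}\log T_n\to\gamma>0$. There are deterministic $t_n\in[T_n/2,T_n]$ such that every subsequential limit in law of $h^n_{t_n}$ is almost surely $\gamma$-stable.*

*Proof.* Take $t_n$ from Lemma 3.2, and suppose that $x\to y$. There are neighborhoods $X$ of $x$ and $Y$ of $y$, and a constant $c>0$, with the following property for large $n$. All sites $x'\in nX$ and $y'\in nY$ satisfy $V(x')-V(y')\ge c\sqrt n$, and satisfy the hypothesis of Lemma 3.1 with $G=(\gamma-c)\sqrt n$.

By Lemma 3.2, the probability that $x'$ is occupied and $y'$ is empty at time $t_n$ is at most $e^{-(c-o(1))\sqrt n}$. By a union bound, with probability tending to one either $nX$ contains no particle or $nY$ contains no hole. So almost surely the limit has no unstable pair in the interior of $X\times Y$. Countably many such sets cover the open relation $x\to y$. ∎

**Proposition 5.2.** *Let $\psi$ be a $\gamma_2$-ceiling, let $0<\gamma_1<\gamma_2$, and let $\varepsilon>0$. Uniformly over initial configurations with $h^n_0\le\psi$,*
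$$\mathbf P\big(h^n_t\le\psi+\varepsilon\ \text{ for all } t\le e^{\gamma_1\sqrt n}\big)\to1 .$$
*The corresponding lower bound holds for floors.*

We give the main argument first and return to this proposition afterwards.

**Proposition 5.3.** *For $\gamma\in D$, let $n^{-1/2}\log T_n(\gamma)\to\gamma$, and let $t_n(\gamma)$ be given by Proposition 5.1. Put $t_n(0)=0$. Every subsequential limit in law of $(h^n_{t_n(\gamma)})_{\gamma\in D\cup\{0\}}$ is almost surely a solution started from $g$. In particular, solutions exist.*

*Proof.* The profiles are $1$-Lipschitz and their boundary values converge, so the family is tight. Proposition 5.1 gives (S1).

Fix $\gamma<\gamma_1<\gamma_2$ as in (S2), a $\gamma_2$-ceiling $\psi$, and $\varepsilon>0$. The event
$$\{h_\gamma<\psi\}\cap\{h_{\gamma_1}\not\le\psi+\varepsilon\}$$
is open. By the Markov property and Proposition 5.2, applied with a threshold between $\gamma_1$ and $\gamma_2$, its probability before the limit tends to $0$. So it is null in the limit.

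Let $\psi$ range over a countable dense set of ceilings, and let $\varepsilon$ and $\gamma_2$ be rational. This gives $h_{\gamma_1}\le C_{\gamma_2}h_\gamma$ almost surely. Monotonicity in $\gamma_2$ removes the restriction to rationals. The bound by floors is symmetric. ∎

*Proof of Theorem 2.1(a).* Let $W$ be rough, and let $\theta<\theta'$. Choose a solution for a tilt strictly between $\theta$ and $\theta'$. Proposition 4.4 applied to it gives
$$\overline S(\theta)\le\underline S(\theta').\tag{5.1}$$
Call $W$ *regular at $\Gamma$* if
$$\lim_{\theta\uparrow0}\underline S(\theta)=\lim_{\theta\downarrow0}\overline S(\theta).$$
This is a Borel condition, by Lemma 4.1.

By (5.1), the function $\theta\mapsto\overline S(\theta)(x)$ is nondecreasing. The potential $W_\theta$ is regular whenever $\theta$ is a continuity point of this function for all rational $x$. So $W_\theta$ is regular for all but countably many $\theta$.

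Now take $W=\sigma B$. By Fubini's theorem, there is a deterministic $\theta$ such that $W_\theta$ is almost surely regular. On $I$, the laws of $W_\theta$ and $W$ are equivalent, by the Cameron–Martin theorem. Hence $W$ is almost surely regular at $\Gamma$.

For regular $W$, (5.1) gives $\underline S(0)=\overline S(0)$. So $\Pi_k$ converges pointwise, and hence uniformly, to a profile $S^M_\Gamma g$. By Proposition 4.4, every solution has $h_\Gamma=S^M_\Gamma g$. Apply this to each $\Gamma\in D$. Existence was shown in Proposition 5.3. ∎

**Proposition 5.4.** *If $W$ is rough and regular at $\Gamma$, and $n^{-1/2}\log T_n\to\Gamma$, then $h^n_{T_n}\to S^M_\Gamma g$ uniformly on $I$, in probability.*

*Proof.* Use Proposition 5.3 with $\Gamma\in D$ and $T_n(\Gamma)=T_n$. By uniqueness, $h^n_{t_n(\Gamma)}\to S^M_\Gamma g$ in probability. It remains to pass from $t_n(\Gamma)$ to $T_n$.

For each $\theta\ne0$, choose a solution for $W_\theta$, and let $\psi^\theta$ be its value at $\Gamma$. By Proposition 4.4 and regularity,
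$$\psi^{-\theta}\le S^M_\Gamma g\le\psi^\theta\qquad(\theta>0),$$
and both bounds converge uniformly to $S^M_\Gamma g$ as $\theta\downarrow0$. By Lemma 4.3(b), for the potential $W$ the profile $\psi^\theta$ is a ceiling and $\psi^{-\theta}$ is a floor at some threshold strictly larger than $\Gamma$.

Apply Proposition 5.2 from time $t_n(\Gamma)$. For every $\varepsilon>0$, it gives $\psi^{-\theta}-\varepsilon\le h^n_{T_n}\le\psi^\theta+\varepsilon$ with probability tending to one. Let $\theta$ and $\varepsilon$ tend to $0$. ∎

We now prove Proposition 5.2. The idea is to write the density of a ceiling as $\mathbf 1\{W<\lambda\}$, for a function $\lambda$ that decreases only where it is far from $W$.

*Proof of Proposition 5.2.* Fix $\gamma\in(\gamma_1,\gamma_2)$. A *run* ending at $z$ is a nonincreasing function $m$ on an interval $[x,z]$, with $x\le z$, such that $x$ is occupied for $\psi$, $m\le W(x)$ and $|W-m|\le\gamma$. Let $\lambda(z)$ be the supremum of $m(z)$ over all runs ending at $z$. If there is no such run, put $\lambda(z)=W(z)-\gamma$. Thus $|W-\lambda|\le\gamma$. The function $\lambda$ has three further properties.

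(i) *If $z$ is occupied, then $\lambda(z)\ge W(z)$.* Use the run that consists of the single point $z$.

(ii) *If $z$ is vacant, then $\lambda(z)\le W(z)$.* By (L), a run with $m(z)>W(z)$ would give $x\to z$ at threshold $\gamma_2$.

(iii) *Let $z<z'$, and let $w_-$ and $w_+$ be the minimum and maximum of $W$ on $[z,z']$. If $w_+-w_-<\gamma$ and $\lambda(z)>w_+-\gamma$, then*
$$\lambda(z')\ge\min\{\lambda(z),\ w_-+\gamma\}.$$
To see this, take a run with $m(z)$ close to $\lambda(z)$, and extend it to $z'$ by the constant $\min\{m(z),w_-+\gamma\}$.

From (iii) and $|W-\lambda|\le\gamma$, we get $\lambda(z')\ge\lambda(z)-(w_+-w_-)$ for all sufficiently close $z<z'$. Since $W$ is uniformly continuous, $\lambda$ has one-sided limits everywhere. It is therefore continuous outside a countable set.

Near a continuity point at which $\lambda=W$, property (iii) shows that $\lambda$ is nondecreasing. So countably many intervals of monotonicity cover $\{\lambda=W\}$, up to a countable set. As $W$ is rough, $\{\lambda=W\}$ is null. By (i) and (ii),
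$$-\psi'=\mathbf 1\{W<\lambda\}\quad\text{a.e.}\tag{5.2}$$

Apply Lemma 3.3 with $\mu(x)=\sqrt n\,\lambda(x/n)$. Suppose that the bond $x$ is falling. Property (iii), with $z=x/n$ and $z'=(x+1)/n$, leaves two possibilities: $\lambda(z)\le w_+-\gamma$ or $\lambda(z')\ge w_-+\gamma$. Here $w_+-w_-\to0$ uniformly in $x$.

In the first case, $V(x)-\mu(x)\ge(\gamma-o(1))\sqrt n$. In the second, $\mu(x+1)-V(x+1)\ge(\gamma-o(1))\sqrt n$. In both cases,
$$\nu_\mu\big(\eta(x)=1,\ \eta(x+1)=0\big)\le e^{-(\gamma-o(1))\sqrt n}.$$
Since $\gamma>\gamma_1$, the error in Lemma 3.3 tends to $0$ for $T=e^{\gamma_1\sqrt n}$.

Normalize $\zeta$ by $H^\zeta(Mn)=\lceil n(\psi(M)+\varepsilon/2)\rceil$. For a.e. $z$, the probability $\nu_\mu(\eta(\lceil nz\rceil)=1)$ tends to $\mathbf 1\{W(z)<\lambda(z)\}$. By (5.2), the mean of the rescaled height of $\zeta$ converges uniformly to $\psi+\varepsilon/2$. By Hoeffding's inequality, at any fixed time this rescaled height lies between $\psi$ and $\psi+\varepsilon$, except with probability $e^{-cn}$.

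The process $\zeta$ is stationary, and the expected number of clock rings up to time $T$ is at most $4MnT=e^{O(\sqrt n)}$. So, with probability tending to one, its rescaled height stays between $\psi$ and $\psi+\varepsilon$ up to time $T$. On this event $H_0\le H^\zeta_0$, and Lemma 3.3 completes the proof. ∎

*Proof of Theorem 2.1(b),(c) and Theorem 2.2.* By Skorokhod's theorem, we can realize the environments and initial configurations so that $W_n\to W$ and $h^n_0\to g$ locally uniformly, almost surely. Fix $\Gamma$ and times $T_n$ with $n^{-1/2}\log T_n\to\Gamma$.

Almost surely, $W$ is rough and is regular at $\Gamma$ on every $[-M,M]$. Also, for every $\ell>0$, there are intervals of length $\ell$, arbitrarily far out in both directions, on which $W$ both rises and falls by more than $2\Gamma$. Fix a realization with these properties.

Write $h^{n,M}$ for the closed process on $[-Mn,Mn]$, and $h^{n,\infty}$ for the process on $\mathbb Z$. Given $R$ and $\ell$, choose two intervals as above, one on each side of $[-R,R]$, and a point $z_\pm$ in each. Let $M,M'\le\infty$ be so large that both intervals lie in the interiors of $[-M,M]$ and $[-M',M']$.

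By Lemma 3.4, with probability tending to one, each of $h^{n,M}$ and $h^{n,M'}$ stays within $2\ell+o(1)$ of its initial value at $z_\pm$ up to time $T_n$. By (M), it follows that
$$\sup_{[-R,R]}\big|h^{n,M}_{T_n}-h^{n,M'}_{T_n}\big|\le4\ell+o(1)\tag{5.3}$$
with probability tending to one.

For finite $M$ and $M'$, Proposition 5.4 and (5.3) show that $S^M_\Gamma g$ is Cauchy on $[-R,R]$. Its limit $S_\Gamma g$ is stable by Lemma 4.1. This proves Theorem 2.1(b), and Lemma 4.5 gives (c).

Taking $M'=\infty$ in (5.3) shows that $h^n_{T_n}\to S_\Gamma g$ locally uniformly, in probability. Convergence in probability holds jointly for finitely many values of $\Gamma$. This proves the first assertion of Theorem 2.2.

Finally, let $u_n(x)=\eta_{T_n}(\lceil nx\rceil)$, and let $u$ be the density of $S_\Gamma g$. Convergence of the profiles gives weak convergence of $u_n$ to $u$. Since $u\in\{0,1\}$ a.e.,
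$$\int_{-R}^R|u_n-u|=\int_{-R}^R\big[u_n(1-u)+u(1-u_n)\big]\longrightarrow2\int_{-R}^Ru(1-u)=0 .$$
This proves the second assertion. ∎

*Proof of Corollary 2.3.* Take $n=\lfloor(\log t)^2/\sigma^2\rfloor$, so that $\Gamma=\sigma$. Multiplying both $W$ and the thresholds by a constant does not change the relation $x\to y$. Theorem 2.2 therefore gives the limit of the current.

The limit does not depend on the choice of initial data or environment law. Applying the theorem to Bernoulli initial data shows that $S_1g(x)+\alpha x$ has the law of $\mathcal J_\alpha$ for every $x$. Applying it to the reflected system shows that this law is symmetric.

Particles keep their order, so $X_t>x$ if and only if $H_t(x)\ge0$. Hence
$$\mathbb P(X_t>rn)\to\mathbb P(\mathcal J_\alpha>\alpha r)$$
whenever $\alpha r$ is a continuity point of the law of $\mathcal J_\alpha$.

For the tails, take $W=B$ and $\Gamma=1$, and write $h=S_1g$. If $B$ rises by more than $2$ within $[0,r/2]$, then Lemma 3.4 gives $\mathcal J_\alpha\le r$. By independence of increments, the probability that there is no such rise is at most $e^{-cr}$ for large $r$.

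Conversely, for $L\ge3$ the event that $|B(x)+x|<1/4$ on $[-L,L]$ has probability at least $e^{-CL}$. On this event, $x\to y$ for all $x\in[-L,-1]$ and $y\in[0,L]$. So either $[-L,-1]$ has no occupied point or $[0,L]$ has no vacant point. Thus
$$h(0)\ge\min\{h(-L)-1,\ h(L)+L\}.$$
Moreover, $B$ falls by more than $2$ on each of $[-L,-L+3]$ and $[L-3,L]$. By Lemma 3.4, $h(\pm L)\ge g(\pm L)-3$. Hence $\mathcal J_\alpha\ge\min(\alpha,1-\alpha)L-4$, which gives the lower bound. ∎

*Proof of Corollary 2.4.* The step profile is a floor at every threshold. So every partial product in (2.1) lies above $g$. Let $\psi\ge g$ be a $\Gamma$-ceiling on $\mathbb R$. Its restriction to $[-M,M]$ is a ceiling at every threshold up to $\Gamma$, so every partial product lies below $\psi$. Hence $g\le S_\Gamma g\le\psi$. By Theorem 2.1(b), $S_\Gamma g$ is itself a $\Gamma$-ceiling. ∎

## Appendix: The moving particle inequality

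We prove Lemma 3.1. By reflection, we may assume that $x<y$. We first split the potential into a nonincreasing part and a part bounded by $G$. For $x\le z\le y$, put
$$m(z)=\max\Big\{V(y),\ \max_{z\le z'\le y}V(z')-G\Big\},\qquad U(z)=V(z)-m(z).$$
The function $m$ is nonincreasing, and its increments are bounded by $K$. So the increments of $U$ are bounded by $2K$. The hypotheses (P1)–(P3) give
$$|U|\le G,\qquad U(x)\ge0,\qquad U(y)=0 .$$

Fix $\eta$ with $\eta(x)=1$ and $\eta(y)=0$. Identify configurations with their sets of occupied sites, and let $A=\eta-x$. For a configuration $\xi$, put $U(\xi)=\sum_{x\le z\le y}U(z)\xi(z)$. We construct a path of right jumps from $\eta=A+x$ to $\eta^{xy}=A+y$.

Call a site in $(x,y)$ a *stop* if it is not in $A$ and has $U\le2K$. List $x$, the stops, and $y$ from left to right. The path visits $A+v$ for each $v$ in this list. It suffices to connect $A+v$ to $A+v'$ for consecutive members $v<v'$.

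Put $A'=A+v+v'$, so that we must go from $A'-v'$ to $A'-v$. Call a site in $(v,v')$ a *mark* if it is in $A$ and has $U\ge0$. List $v'$, the marks, and $v$ from right to left. The path visits $A'-w$ for each $w$ in this list. It now suffices to connect $A'-w'$ to $A'-w$ for consecutive members $w<w'$.

Strictly between $w$ and $w'$, the sites of $A$ have $U<0$, and the other sites have $U>2K$. Sites of these two kinds cannot be adjacent. So one of two cases occurs.

*All sites between $w$ and $w'$ are in $A$.* Move the hole from $w'$ to $w$. The configurations visited are $\xi=A'-z$ with $w\le z\le w'$. They satisfy
$$U(\xi)=U(A)+U(v)+U(v')-U(z).$$

*No site between $w$ and $w'$ is in $A$.* Move the particle from $w$ to $w'$. The configurations visited are $\xi=A'-w-w'+z$ with $w\le z\le w'$. They satisfy
$$U(\xi)=U(A)+[U(v)-U(w)]+[U(v')-U(w')]+U(z).$$

We have $U(v)\le U(x)+2K$ and $U(v')\le2K$. Also, either $w=v$ or $U(w)\ge0$, and either $w'=v'$ or $U(w')\ge0$. So in both cases
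$$U(\xi)\le U(A)+U(x)+4K+G=U(\eta)+4K+G .$$
Every step of the path is a right jump, so $\sum_z m(z)\xi(z)$ never increases along it. Therefore every configuration $\xi$ on the path satisfies
$$\pi(\eta)\le e^{G+4K}\pi(\xi).\tag{A.1}$$

The path has $y-x\le N$ steps. The configuration $\eta$ can be recovered from $\xi$, the sites $v,v',w,w',z$, and the case that applies. So each edge of the configuration graph is used by at most $2N^5$ paths. By the Cauchy–Schwarz inequality along each path, (A.1) and (3.1),
$$\sum_{\eta:\ \eta(x)=1,\ \eta(y)=0}\pi(\eta)\big(f(\eta^{xy})-f(\eta)\big)^2\le 2\kappa^{-1}e^{4K}N^6e^{G}\,\mathcal E(f).\qquad∎$$
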